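\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}

\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bS{{\mathbb S}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cI{{\mathcal I}}
\newcommand\cV{{\mathcal V}}
\newcommand\ve{\varepsilon}
\newcommand{\Const}{C_\#}
\newcommand{\const}{c_\#}
\newcommand{\med}{\operatorname{med}}

\begin{document}

\title[Delocalization of the Poisson Lorentz gas]{Delocalization of the Poisson Lorentz gas up to the percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
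We study a point particle among Poisson distributed, possibly overlapping, spherical obstacles in $\bR^d$, $d\ge3$, at fixed density. At every density below the percolation threshold of the vacant set, we prove that almost every trajectory in the infinite void is transient and that the motion there is at least diffusive. At every density, a typical trajectory is bounded only if its void is bounded. Thus the localization transition of the Lorentz gas coincides with the percolation transition. The proof represents the deterministic motion exactly by a countable Markov chain, and compares this chain with the geometry of the voids. We do not obtain a diffusive upper bound, and hence no central limit theorem.
\end{abstract}
\maketitle

\section{Introduction}
In the model that Lorentz proposed for conduction in metals, a point particle bounces elastically among fixed spheres scattered at random. In its standard form the centres are the points of a Poisson process and the spheres may overlap. The basic question is how the particle moves over long times when the density is held fixed.

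Rigorous answers exist mostly in two other regimes. In the low density limit the motion is described by the linear Boltzmann equation \cite{Ga,Sp,BBS}, and Lutsko and T\'oth \cite{LT} have followed it in dimension three well beyond the kinetic time scale. For periodic obstacles with finite horizon, the central limit theorem is classical in the plane \cite{BSC}. In higher dimension it was known under a complexity hypothesis \cite{BT}, and it has recently been proved for spheres in dimension three \cite{CCL}. For non periodic obstacles at fixed density there are results on recurrence, ergodicity and mixing \cite{Le03,Le06,CL} and on local perturbations \cite{DSV}; see \cite{DL26} for a survey. These concern disjoint obstacles in the plane, with bounded free flights.

The Poisson gas has unbounded flights, corners, and cavities with arbitrarily narrow exits. At high density every void is bounded and the particle is trapped. Since the work of Hauge and Cohen on the wind-tree model \cite{HC}, trapping has been expected to set in at a percolation threshold. Simulations support this with great precision \cite{HFF}, and \cite{CM} recounts the history. The difficult half of the statement is that the deterministic particle really escapes whenever the geometry allows it to. This half is our main result.

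We follow a programme of Aimino and Liverani \cite{AL}: first replace the deterministic walk by an equivalent probabilistic one, then study the latter. They carried out the first step for a class of expanding interval maps, obtaining walks with exponentially decaying memory. Demers and Liverani \cite{DL23} did so for a planar Lorentz gas with modified gates. We do not prove the uniform loss of memory conjectured in \cite{AL}. Instead we let the memory have a random, almost surely finite, length. This yields an exact Markov chain for the unmodified Poisson gas.

\subsection{Results and structure of the paper}
Section \ref{sec:model} describes the model and states the results, Theorems \ref{thm:erg} and \ref{thm:main}.

In Section \ref{sec:strings} we compare orbits that visit the same obstacles. We use the convexity of the length, an idea taken from Burago, Ferleger and Kononenko \cite{BFK}. In Section \ref{sec:markov} we build the Markov chain. The device of a random range of dependence comes from the theory of chains with long memory \cite{Ka,CFF}.

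Section \ref{sec:local} contains the main dynamical estimate, a Poincar\'e inequality for the chain whose constant is uniform over a compact class of configurations. It rests on Hopf's argument and on an estimate similar to the tail bound in the local ergodic theorem of Sinai and Chernov \cite{SC,BCST}. We use them to show that a limit of almost invariant sets has finite perimeter, which hyperbolicity forbids. No growth lemma and no complexity bound is needed.

Section \ref{sec:perc} provides the percolation input, and Section \ref{sec:proofs} concludes the proofs.

\begin{notation}
We write $\Const,\const$ for positive constants that depend only on $d$, and $C_A$ for constants that may also depend on the parameter $A$ of Section \ref{sec:tame}. Their values may change from line to line. $B(y,r)$ is an open ball and $\bS$ is the unit sphere.
\end{notation}

\section{The Poisson Lorentz gas}\label{sec:model}
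Let $d\ge3$ and let $\omega$ be a Poisson process of intensity $\rho>0$ in $\bR^d$, with law $\bP$. The obstacles are the closed unit balls $B_c$, $c\in\omega$. Let $\cV$ be the complement of their union, and call its connected components \emph{voids}. Almost surely there is at most one unbounded void \cite{MR}. We denote it by $\cV_\infty$ and set
\[
\rho_c=\sup\{\rho:\bP(\cV_\infty\neq\emptyset)>0\}.
\]
The particle moves at unit speed and is reflected specularly. This defines, almost everywhere, a flow $\Phi^t$ on $\cV\times\bS$ that preserves $m=dq\,dv$. When $\cV_\infty$ exists, let $\mathbf P$ be the law under which the particle starts at the origin with uniform velocity, and $\omega$ is conditioned on $0\in\cV_\infty$. Let $X(t)$ and $V(t)$ be the position and the velocity. The process seen from the particle, $(\omega-X(t),V(t))$, is stationary under $\mathbf P$.

\subsection{The results}
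\begin{thm}\label{thm:erg}
Let $\rho>0$. For almost every $\omega$, the flow is ergodic in each bounded void, and almost every orbit in $\cV_\infty$ is unbounded. When $\cV_\infty$ exists, the process seen from the particle is ergodic under $\mathbf P$.
\end{thm}

\begin{thm}\label{thm:main}
Let $0<\rho<\rho_c$. Then:
\begin{enumerate}
\item[(a)] $|X(t)|\to\infty$ as $t\to\infty$, $\mathbf P$-almost surely;
\item[(b)] $\displaystyle\lim_{\ve\to0}\limsup_{T\to\infty}\frac1T\int_0^T\mathbf P\big(|X(t)|\le\ve\sqrt T\big)\,dt=0$.
\end{enumerate}
In particular, $\liminf_{T\to\infty}T^{-2}\int_0^T\mathbf E|X(t)|^2dt>0$.
\end{thm}

\begin{rem}
The range of densities is optimal up to its endpoint, since all trajectories are bounded for $\rho>\rho_c$. One expects $X$ to converge to a Brownian motion under diffusive scaling. We do not prove this: our argument does not exclude superdiffusion.
\end{rem}

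An orbit, or a segment of one, is \emph{regular} if each contact with the obstacles is transversal and occurs at a point of exactly one obstacle. Its $j$-th collision occurs at time $t_j$ and at the point $q_j\in\partial B_{c_j}$, with normal $n_j=q_j-c_j$ and outgoing velocity $v_j$. \emph{Flight} $j$ goes from $q_j$ to $q_{j+1}$ and has length $\tau_j$. We put $\lambda_j=2\langle v_j,n_j\rangle$, so that $v_j-v_{j-1}=\lambda_jn_j$, and we write $P_j$ for the projection onto $v_j^\perp$. The collision map preserves $\mu=\frac12\lambda_0\,dq_0\,dv_0$, and $m=d\mu\,dt$.

\subsection{Tame configurations}\label{sec:tame}
A configuration is \emph{$A$-tame}, $A\ge1$, if for all $r\ge1$:
\begin{description}
\item[(Sep)] distinct centres in $B(0,r)$ are at distance at least $A^{-1}r^{-11}$;
\item[(Hor)] every segment of length $A\sqrt r$ in $B(0,r)$ passes within distance $1/2$ of a centre.
\end{description}
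Then $B(0,r)$ contains at most $C_Ar^{\Const}$ centres, and the $A$-tame configurations form a compact set for local convergence. Counting close pairs and empty cylinders gives, for $R\ge1$,
\begin{equation}\label{eq:tame}
\bP\big(\text{{\bf (Sep)} or {\bf (Hor)} fails for some }r\in[R,2R]\big)\le\ve_AR^{-10d},
\end{equation}
where $\ve_A\to0$ as $A\to\infty$. This event depends only on the centres in $B(0,2R+1)$.

We call $\omega$ \emph{typical} if it is $A$-tame for some $A$ and, for $\mu$-almost every orbit, $t_n/n$ has limits in $(0,\infty)$ as $n\to\pm\infty$. Almost every $\omega$ is typical, by \eqref{eq:tame} and Birkhoff's theorem for the Palm law of the stationary random measure $\mu$.

A piece of orbit has \emph{horizon} $H\ge1$ if every segment of length $H$ that starts within distance $2$ of it passes within $1/2$ of a centre. In an $A$-tame configuration, pieces in $B(0,r)$ have horizon $4A^2\sqrt r$. With horizon $H$, flights are shorter than $H$, and
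\begin{equation}\label{eq:turn}
\textstyle\sum\lambda_j\ge 1/(2H)\quad\text{over every time interval of length }H.
\end{equation}
Indeed, otherwise the orbit would stay at distance less than $1/2$ from a segment of length $H$, and would enter an obstacle.

\subsection{Jacobi fields}
A Jacobi field $y(t)\perp V(t)$ is affine along flights. At a collision it obeys $y^+=R_jy^-$ and $\dot y^+=R_j\dot y^-+\Theta_jy^+$, see \cite{SC,BCST}. Here $R_j$ is the reflection in $n_j^\perp$ and
\[
\Theta_j=\lambda_jP_j+4\lambda_j^{-1}P_jn_j\otimes P_jn_j,\qquad \lambda_jP_j\le\Theta_j\le4\lambda_j^{-1}P_j .
\]
Hence $|y|$ is convex, and its derivative jumps by at least $\lambda_j|y|$ at collision $j$. By \eqref{eq:turn}, if $|y|$ is nondecreasing at time $0$ and the horizon is $H$, then
\begin{equation}\label{eq:expand}
|y(t)|\ge(3/2)^{\lfloor t/2H\rfloor}|y(0)|.
\end{equation}
To a covector $(\xi_q,\xi_v)$ at $(q,v)$ with $\xi_q\perp v$ we associate the Jacobi field with $y(0)=\xi_v$ and $\dot y(0)=-\xi_q$. Since the flow is symplectic, this correspondence commutes with the flow.

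\section{Strings}\label{sec:strings}
Throughout this section $\omega$ is $A$-tame. A \emph{word} is a sequence $\sigma=(c_a,\dots,c_b)$ of centres. A \emph{string} on $\sigma$ consists of points $q_j\in B_{c_j}$, vectors $|v_j|\le1$ and numbers $\tau_j,\lambda_j\ge0$ such that, with $n_j=q_j-c_j$,
\[
\begin{aligned}
q_{j+1}-q_j&=\tau_jv_j,&\tau_j(1-|v_j|)&=0&&(a\le j<b),\\
v_j-v_{j-1}&=\lambda_jn_j,&\lambda_j(1-|n_j|)&=0&&(a<j<b).
\end{aligned}
\]
These are the optimality conditions for a convex problem: minimize $\sum|q_{j+1}-q_j|$ over $q_j\in B_{c_j}$, with $q_a$ and $q_b$ fixed. So there is a string with any given endpoints, and every string is a minimizer. Its length exceeds by at most $4$ the minimal length $|\sigma|$ with free endpoints.

Regular segments are strings. Conversely, call flight $j$ of a string \emph{clear} if $\tau_j,\lambda_j,\lambda_{j+1}>0$ and $[q_j,q_{j+1}]$ meets no obstacle other than $B_{c_j}$ and $B_{c_{j+1}}$. When the endpoints lie on their spheres, we use here $\lambda_a=2\langle v_a,n_a\rangle$ and $\lambda_b=-2\langle v_{b-1},n_b\rangle$. Such a string is a regular segment if all its flights are clear.

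\begin{lem}\label{lem:sing}
Regular collisions do not accumulate in finite time. There are countably many smooth hypersurfaces in $\cV\times\bS$ with the following property. If the orbit of $x$ has its first singular contact at time $t^*>0$, then $x$ lies on one of them whose conormal at $x$ has a Jacobi field with $y(t^*)=0$.
\end{lem}
\begin{proof}
Suppose collisions accumulate at time $t^*$ and at the point $q^*$. Eventually only obstacles containing $q^*$ are hit. By minimality, $t_j-t_i\le|q_i-q^*|+|q^*-q_j|$ for large $i<j$. Letting $j\to\infty$ shows that the orbit is straight after $t_i$, a contradiction.

Given the preceding word, the line of the last flight depends on $x$ through a submersion. At a singular contact this line is either tangent to a sphere, or meets transversally two spheres at a point of their intersection. Each condition defines locally a hypersurface of lines. At the contact point, its conormal has $\xi_v=0$. In the first case this is seen by differentiating the distance from the centre to the line. In the second case it holds because all nearby lines through that point belong to the hypersurface.
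\end{proof}

\subsection{Shadowing}
Consider a regular segment and a second string on the same word. We mark the second with primes and write $\delta q_j=q_j'-q_j$, $\delta v_j=v_j'-v_j$. Put $Q_j^-=\langle\delta q_j,\delta v_{j-1}\rangle$ and $Q_j^+=\langle\delta q_j,\delta v_j\rangle$, so that $|Q_j^\pm|\le4$. The definition of a string gives
\begin{equation}\label{eq:energy}
\begin{aligned}
Q_{j+1}^--Q_j^+&=(\tau_j+\tau_j')(1-\langle v_j,v_j'\rangle)\ge\tfrac12(\tau_j+\tau_j')|\delta v_j|^2,\\
Q_j^+-Q_j^-&=(\lambda_j+\lambda_j')(1-\langle n_j,n_j'\rangle)\ge\tfrac12\lambda_j|\delta q_j|^2 .
\end{aligned}
\end{equation}
Thus $Q$ is nondecreasing. We call its increase over a stretch the \emph{energy} of the stretch. In particular, a regular segment is the only string with its word and endpoints.

Assume that the segment has horizon $H$. A \emph{block} is a stretch of duration in $(H,5H]$ that begins just after a collision and ends just before one.

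\begin{lem}\label{lem:shadow}
\emph{(a)} On a block of energy $E$, each flight satisfies $|P_j\delta q_j|+|P_j\delta q_{j+1}|\le\Const\sqrt{HE}$.

\emph{(b)} Going forward for a time $t$ multiplies the negative part of $Q$ by at most $\Const e^{-\const t/H}$. The same holds for the positive part going backward. In particular, a stretch at time distance at least $t$ from both ends has energy at most $\Const e^{-\const t/H}$.
\end{lem}
\begin{proof}
Let $Y$ be the largest of the quantities $|P_j\delta q_j|$, $|P_j\delta q_{j+1}|$ in the block. By \eqref{eq:turn} and \eqref{eq:energy}, some interior collision has $|\delta q_j|^2\le4HE$. At an interior collision,
\begin{equation}\label{eq:jump}
\big||P_j\delta q_j|^2-|P_{j-1}\delta q_j|^2\big|=\lambda_j|\langle\delta q_j,n_j\rangle\langle\delta q_j,v_j+v_{j-1}\rangle|\le4(Q_j^+-Q_j^-).
\end{equation}
Along a flight, $|P_j\delta q|$ changes by at most $\tau_j'|\delta v_j|$. By minimality $\sum\tau_j'\le5H+4$, so these changes add up to at most $\Const\sqrt{HE}$. Hence $Y^2\le\Const HE+\Const Y\sqrt{HE}$, which is (a).

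Some flight of the block has $1-\langle v_j,v_j'\rangle\le E/H$. For this flight
\[
|Q_j^+|\le Y|\delta v_j|+2(1-\langle v_j,v_j'\rangle)\le\Const E .
\]
If $Q$ is negative at the end of the block, it follows that $|Q_{\rm end}|\le\Const(|Q_{\rm start}|-|Q_{\rm end}|)$. So each block contracts the negative part by a fixed factor. The positive part is symmetric.
\end{proof}

\subsection{Margins}
For a regular orbit, let $e_j$ be the distance from $q_j$ to the obstacles other than $B_{c_j}$. Let $g_j$ be the distance from flight $j$ to the obstacles other than $B_{c_j}$ and $B_{c_{j+1}}$. Note that $\tau_{j-1},\tau_j\ge e_j$. The \emph{margin} of flight $j$ is
\[
\beta_j=\min\big\{1,\ \lambda_j^2,\ \lambda_{j+1}^2,\ \sqrt{\lambda_j}\,e_j,\ \sqrt{\lambda_{j+1}}\,e_{j+1},\ g_j\big\}.
\]

\begin{lem}\label{lem:clear}
If a block containing the flights $j-1,j,j+1$ has energy $E\le\const\beta_j^2/H$, then flight $j$ of the second string is clear. Moreover $\lambda_j'\ge\lambda_j/2$ and $\tau_{j-1}'\ge e_j/2$.
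\end{lem}
\begin{proof}
Let $i\in\{j,j+1\}$. Since $\beta_j^2\le\lambda_ie_i^2$ and $\beta_j^2\le\sqrt2\lambda_i^2e_i$, \eqref{eq:energy} gives
\begin{equation}\label{eq:small}
|\delta q_i|\le e_i/4,\qquad|\delta v_{i-1}|,|\delta v_i|\le\lambda_i/4 .
\end{equation}
Hence $\lambda_i'\ge\lambda_i/2$, and both flights adjacent to $q_i'$ have length at least $e_i/2$. Project $[q_j',q_{j+1}']$ on the line of flight $j$. By Lemma \ref{lem:shadow}(a), points move by at most $\beta_j/4$. The projection is contained in the union of flight $j$ and the two closed balls of radius $e_i/4$ around the $q_i$. So no other obstacle is met.
\end{proof}

\begin{lem}\label{lem:margin}
For $R,T\ge1$ and $\ve>0$, the points over $B(0,R)$ whose orbit has, within time $T$, a flight of margin less than $\ve$ have $m$-measure at most $C_A(R+T)^{\Const}\ve$.
\end{lem}
\begin{proof}
By invariance it suffices to show that $\mu(q_0\in B(0,r),\ \beta_0<\ve)\le C_Ar^{\Const}\ve$. The terms with index $1$ are treated like those with index $0$.

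On each obstacle, $\mu(\lambda_0^2<\ve)\le\Const\ve$. For $s\le1$, the set $\{q\in\partial B_c:1<|q-c'|<1+s\}$ confines $\langle q-c,c'-c\rangle/|c'-c|$ to an interval of length $2s/|c-c'|$. As $d\ge3$, its area is at most $\Const s/|c-c'|$. By {\bf (Sep)}, the area of $\{e_0<s\}$ is at most $C_Ar^{\Const}s$. The law of $\lambda_0$ does not depend on $q_0$, and $\lambda_0^{-1/2}$ is integrable. This bounds $\mu(\sqrt{\lambda_0}e_0<\ve)$.

Finally, suppose $g_0<\ve\le\min\{e_0,e_1\}$. Then the flight contains the point of its line closest to some centre, at a distance in $(1,1+\ve)$. Such lines have measure at most $\Const\ve$ per centre.
\end{proof}

\section{Equivalence with a Markov chain}\label{sec:markov}
\subsection{Weights}
Take a regular segment with collisions $a,\dots,b$. Let $U_j$ be the curvature, just after collision $j$, of the front issued from the point $q_a$. We view it as a nonnegative $d\times d$ matrix vanishing on $v_j$. Then
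\begin{equation}\label{eq:ric}
U_{a+1}^-=\tau_a^{-1}P_a,\qquad U_j=R_jU_j^-R_j+\Theta_j,\qquad U_{j+1}^-=U_j(1+\tau_jU_j)^{-1}.
\end{equation}
Set $w_j=\det(1+\tau_jU_j)^{-1}$. Since $U_j^-\le\tau_{j-1}^{-1}$,
\begin{equation}\label{eq:wlow}
\big[1+\tau_j(\tau_{j-1}^{-1}+4\lambda_j^{-1})\big]^{1-d}\le w_j\le1 .
\end{equation}
For a fixed word, regular segments are parametrized by their endpoints. The change of variable from $v_a$ to $q_b$ gives
\begin{equation}\label{eq:density}
d\mu=\frac{\lambda_a}{2\tau_a^{d-1}}\Big(\prod_{a<j<b}w_j\Big)\frac{\lambda_b}2\,dq_a\,dq_b .
\end{equation}
We shall expand each $w_j$ into nonnegative terms that depend on finitely many letters.

For a word and $k\ge1$, the \emph{window} $I_j^k=[a,b]$ is defined as follows. The index $a\le j-1$ is the largest with $|(c_a,\dots,c_j)|\ge k$. The index $b\ge j+2$ is the smallest with $|(c_{j+1},\dots,c_b)|\ge k$. The window is determined by the letters in it. On a regular orbit with horizon $H$, it extends on each side of flight $j$ for a time between $k$ and $k+4+H$.

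Put $w_j^k=0$ unless flight $j$ is clear for \emph{every} string on the window. In that case let $w_j^k$ be the infimum of $w_j$ over all regular segments whose word contains the window, with $\inf\emptyset=1$. Then $w_j^k$ depends only on the letters in the window and is nondecreasing in $k$. Let $w_j^0=0$ and $w_j^\infty=\lim_kw_j^k$.

\begin{lem}\label{lem:window}
Suppose that on $I_j^k$ a regular orbit has horizon $H\le k$ and all its margins are at least $\beta$. Suppose also that $\ve:=\Const(k/\beta)^{\Const}e^{-\const k/H}\le1$. Then $w_j^k>0$, and $w_j^k\le w_j\le(1+\ve)w_j^k$ for every regular segment containing the window. In particular $w_j^\infty\le(1+\ve)w_j^k$.
\end{lem}
\begin{proof}
Compare the orbit with any string on the window. By Lemma \ref{lem:shadow}, the energy within time $k/2$ of flight $j$ is at most $\Const e^{-\const k/H}$. So flight $j$ is clear by Lemma \ref{lem:clear}.

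Now take a regular segment containing the window, and a collision $i$ with $t_j-t_i\in[k/4,k/2]$. Restart \eqref{eq:ric} from a point source at collision $i$, once along the orbit and once along the segment. There are at most $\Const k/\beta$ steps. By \eqref{eq:energy}, at each step the data differ by at most $\Const\beta^{-\Const}e^{-\const k/H}$. The map $U\mapsto U(1+\tau U)^{-1}$ is $1$-Lipschitz on nonnegative matrices, because
\begin{equation}\label{eq:resolvent}
U(1+\tau U)^{-1}-U'(1+\tau U')^{-1}=(1+\tau U)^{-1}(U-U')(1+\tau U')^{-1}.
\end{equation}
So the errors only add up, and the two restarted solutions differ at $j$ by at most $\Const(k/\beta)^{\Const}e^{-\const k/H}$.

Along the segment, \eqref{eq:resolvent} shows that the restarted solution and the true one differ at $j$ by $M_1^{-T}DM_2^{-1}$. Here $\|D\|\le\Const/\beta$, and $M_1,M_2$ propagate the Jacobi fields of the two fronts. By \eqref{eq:expand}, $\|M_l^{-1}\|\le\Const e^{-\const k/H}$. Hence all regular segments containing the window have the same $w_j$, up to a factor $1+\ve$.
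\end{proof}

\subsection{Marks and states}
Given an orbit, draw independent \emph{marks} $k_j\ge1$ with
\[
\operatorname{Prob}(k_j\le k)=w_j^k/w_j^\infty,\qquad\text{and put}\quad\Delta_j=w_j^{k_j}-w_j^{k_j-1}.
\]
From now on, the window of flight $j$ means $I_j^{k_j}$. Let $\tilde\mu$ and $\tilde m$ be the invariant measures on marked orbits obtained from $\mu$ and $m$.

A marked orbit is \emph{$T_0$-moderate} if, for all $T\ge T_0$, every flight within time $T$ has $\beta_j\ge e^{-T^{1/5}}$ and $k_j\le T^{4/5}$. Such an orbit has at most $\Const Te^{T^{1/5}}$ collisions within time $T$.

\begin{lem}\label{lem:moderate}
Given $A,R,\eta$, there is $T_0$ such that, in every $A$-tame configuration, the marked points over $B(0,R)$ that are not $T_0$-moderate have $\tilde m$-measure at most $\eta$.
\end{lem}
\begin{proof}
Let $T\ge R$ be large. By Lemma \ref{lem:margin}, outside a set of measure $C_AT^{\Const}e^{-T^{1/5}}$, all margins within time $3T$ are at least $e^{-T^{1/5}}$. The horizon is at most $C_A\sqrt T$. By Lemma \ref{lem:window}, the conditional probability that some flight within time $2T$ has $k_j>T^{4/5}$ is at most $\exp(\Const T^{1/5}-T^{3/10}/C_A)$. Now sum over dyadic $T$.
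\end{proof}

So the marks are well defined almost everywhere, and the following indices are finite. Let $a_n$ be the least left endpoint of the windows of the flights $j\ge n$. Let $b_n$ be the greatest right endpoint of the windows of the flights $j<n$. The \emph{state} at collision $n$ is the word
\[
s_n=(c_{a_n},\dots,\underline{c_n},\dots,c_{b_n}),
\]
with the letter $c_n$ underlined. We say that it is \emph{located} at $c_n$. Put $\pi(s)=\tilde\mu(s_0=s)$, and discard the states with $\pi(s)=0$. There are countably many states.

A \emph{path} $\gamma$ from a state $s$ at time $p$ to a state $s'$ at time $p'\ge p$ specifies a word on $[a_p,b_{p'}]$ and marks $k_j$, $p\le j<p'$. These data must be compatible with $s$ and $s'$. That is, the word contains the two states, $a_p$ is the least of $a_{p'}$ and the left endpoints of the given windows, and $b_{p'}$ is the greatest of $b_p$ and their right endpoints. We do not assume that an orbit realizes $\gamma$. Let $\tilde\mu(\gamma)$ be the measure of the marked orbits that do, and let $K(\gamma)=\prod_{p\le j<p'}\Delta_j$.

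\begin{prop}\label{prop:product}
For typical $\omega$ there are nonnegative functions $h_n^\pm$ on the states such that, for every path $\gamma$ from $s$ to $s'$,
\[
\tilde\mu(\gamma)=\lim_{n\to\infty}h_n^-(s)K(\gamma)h_n^+(s').
\]
\end{prop}
\begin{proof}
Consider the collisions from $a=p-2n$ to $b=p'+2n$. Call flight $j$ \emph{inner} if $p-n\le j<p'+n$, and \emph{outer} otherwise. Split the density \eqref{eq:density} as $W^-\big(\prod_{\rm inner}w_j\big)W^+$, where $W^\mp$ collect the factors on the left and on the right.

Define $\Psi^-$, a function of $q_a$ and of $(c_a,\dots,c_p)$, as follows. It vanishes unless the left outer flights are clear for every string on this word that starts at $q_a$. In that case it is the infimum of $W^-$ over the regular segments that start at $q_a$ with these letters, or $0$ if there is none. Define $\Psi^+$ in the same way from $q_b$ and $(c_{p'},\dots,c_b)$. Put
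\[
Z_n=\sum\iint\Psi^-\Big(\prod_{\rm inner}\Delta_j\Big)\Psi^+\,dq_a\,dq_b .
\]
The sum is over the words on $[a,b]$ and the inner marks, with windows inside $[a,b]$, that realize $\gamma$. Here the states are computed from the inner marks only.

The factors with $j<p$ involve only letters up to $b_p$. Those with $j\ge p'$ involve only letters from $a_{p'}$ on. The letters in $[a_p,b_{p'}]$ are fixed by $\gamma$. On the left we sum over the letters before $a_p$, and over the marks whose windows have greatest right endpoint $b_p$. The result depends only on $s$. Likewise, the sum on the right depends only on $s'$. Hence $Z_n=h_n^-(s)K(\gamma)h_n^+(s')$.

Where the integrand is positive, the string with endpoints $q_a,q_b$ has only clear flights, so it is a regular segment. By \eqref{eq:density}, $Z_n$ is therefore the $\mu$-integral of
\begin{equation}\label{eq:kernel}
\frac{\Psi^-\Psi^+}{W^-W^+}\sum_{\text{marks realizing }\gamma}\ \prod_{\rm inner}\frac{\Delta_j}{w_j}.
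\end{equation}
This is at most $1$, and it vanishes unless collision $p$ is on a given obstacle.

Fix an orbit along which $t_n/n$ converges and which is moderate for almost all marks. For large $n$, the margins on $[a,b]$ are at least $\exp(-O(n^{1/5}))$ and the horizon is $O(\sqrt n)$. Inner windows of index at most $n^{9/10}$ fit inside $[a,b]$. By Lemma \ref{lem:window}, the weights $\prod\Delta_j/w_j$ approach the law of the inner marks in total variation.

A string that competes in the definition of $\Psi^\pm$ has $Q=0$ at the common endpoint. By Lemma \ref{lem:shadow}, its energy on the three quarters of the stretch nearest to that endpoint is $\exp(-c\sqrt n)$ or less, for some $c>0$. The proof of Lemma \ref{lem:window} then gives $\Psi^\pm/W^\pm\to1$. On the left no restart is needed, because the source is the same.

So \eqref{eq:kernel} tends to the conditional probability of $\gamma$ given the orbit. The claim follows by dominated convergence.
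\end{proof}

Taking $p=p'$ gives $\pi(s)=\lim h_n^-(s)h_n^+(s)$. So $h_n^\pm(s)$ are positive and finite for large $n$.

\begin{thm}\label{thm:markov}
For typical $\omega$, the sequence $(s_n)_{n\in\bZ}$ is, under $\tilde\mu$, a Markov chain with stationary measure $\pi$. It determines the orbit.
\end{thm}
\begin{proof}
If $\gamma_1$ ends and $\gamma_2$ starts at $s$, Proposition \ref{prop:product} gives $\tilde\mu(\gamma_1\gamma_2)\pi(s)=\tilde\mu(\gamma_1)\tilde\mu(\gamma_2)$. Summing over the marks yields the Markov property. The states determine the word, and the word determines the orbit by Lemma \ref{lem:shadow}.
\end{proof}

Let $P$ be the transition matrix. For a function $F$ on the states and $B\subset\bR^d$, put
\[
\cE(F;B)=\sum_{s\text{ located in }B}\ \sum_{s'}\pi(s)P(s,s')\,(F(s)-F(s'))^2,\qquad\cE(F)=\cE(F;\bR^d).
\]
The chain need not be reversible. Still, by stationarity, $\cE(F)=2\langle F,(1-P)F\rangle_\pi$ for $F\in\ell^2(\pi)$. The \emph{graph} of the chain joins $s$ and $s'$ when $P(s,s')+P(s',s)>0$.

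\section{Local ergodicity with uniform constants}\label{sec:local}
Index the orbit of $x\in\cV\times\bS$ so that $x$ lies on flight $0$. To a function $F$ on the states we associate the function $f(x)$, the average of $F(s_0)$ over the marks. Call $\cE(F;B)$ the \emph{flux} in $B$ when $F$ takes only the values $0$ and $1$.

\begin{prop}\label{prop:compact}
Let $\omega_i$ be typical and $A$-tame, and let $\omega_i\to\omega$ locally. Let $F_i$ be $\{0,1\}$-valued functions on the states of $\omega_i$, whose flux in each ball tends to $0$. Then a subsequence of $(f_i)$ converges in $L^1_{\rm loc}(\cV\times\bS)$. Over each void of $\omega$ the limit is constant, equal to $0$ or $1$.
\end{prop}

The proof occupies Sections \ref{sec:glue} and \ref{sec:bv}. We first draw two consequences.

\begin{cor}\label{cor:conn}
For typical $\omega$, the states of the orbits in a given void all lie in one connected component of the graph.
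\end{cor}
\begin{proof}
Apply Proposition \ref{prop:compact} to a constant sequence, with $F$ the indicator of a component.
\end{proof}

Given $\delta>0$ and $B(y,\delta)\subset\cV$, let $\nu_y$ be the law of $s_0$ when $x$ is uniform in $B(y,\delta)\times\bS$. Let $\med_yF$ be the smallest median of $F$ under $\nu_y$. Note that $\nu_y\le\Const\delta^{1-d}\pi$.

\begin{cor}\label{cor:poincare}
Given $A,R,\delta$, there is $C_\star$ with the following property. Let $\omega$ be typical and $A$-tame. Let $y,y'$ be joined by a curve in $B(0,R)$ that stays at distance at least $2\delta$ from the obstacles. Then, for every real function $F$ on the states,
\[
|\med_yF-\med_{y'}F|^2\le C_\star\,\cE(F;B(0,C_\star)).
\]
\end{cor}
\begin{proof}
We claim that there is $\kappa=\kappa(A,R,\delta)>0$ such that any $\{0,1\}$-valued $F$ with $\nu_y(F)\le\frac12\le\nu_{y'}(F)$ has flux at least $\kappa$ in $B(0,1/\kappa)$. Otherwise there is a sequence of counterexamples, along which we may assume that the configurations, the points and the curves converge. The limit points lie in the same void. By Proposition \ref{prop:compact}, the two averages then tend to the same value, $0$ or $1$. This is impossible.

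Apply the claim to the indicator of $\{F>\theta\}$ for $\theta$ between the two medians, and integrate in $\theta$. This gives
\[
\kappa\,|\med_yF-\med_{y'}F|\le\sum_{s\text{ located in }B(0,1/\kappa)}\ \sum_{s'}\pi(s)P(s,s')|F(s)-F(s')| .
\]
The states in this sum have bounded total mass, so the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Gluing a past to a future}\label{sec:glue}
Fix $A$ and $R\ge1$. For $h>0$, call $x$ \emph{$h$-robust} if, for all $T\ge1$, every flight within time $T$ has margin at least $\Gamma hT^{-N}$. We take $N=\Const$ so large that Lemma \ref{lem:margin}, summed over dyadic $T$, gives
\begin{equation}\label{eq:robust}
m\big(x\text{ over }B(0,R):\ x\text{ is not $h$-robust}\big)\le C_AR^{\Const}\Gamma h .
\end{equation}
The constant $\Gamma=C_AR^{\Const}$ is chosen in the next proof. It is essential that \eqref{eq:robust} is linear in $h$ and that $\Gamma$ does not depend on $\delta$.

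\begin{lem}\label{lem:glue}
Let $0<\delta<1$ and $h\le h_0(A,R,\delta)$. Let $x=(q,v)$ and $x'=(q',v')$ be $h$-robust points over $B(0,R)$, at distance at least $\delta$ from the obstacles. Assume $|v-v'|\le h$ and $|q-q'|\le\delta h$. Consider the glued word $(\dots,c_{-1},c_0,c_1',c_2',\dots)$. For each $T$ there are $k_\star$ and $c_\star>0$, depending only on $A,R,\delta,h,T$, such that $w_j^{k_\star}\ge c_\star$ for all flights of this word within time $T$ of the junction.
\end{lem}
\begin{proof}
Take any string on the window $I_j^{k_\star}$. We mark it with stars and write $u=v_0^*$. Compare it with the orbit of $x$ up to collision $0$, and with the orbit of $x'$ from collision $1$ on. The values of $Q$ next to the junction are
\[
Q^L=\langle q_0^*-q_0,u-v\rangle,\qquad Q^R=\langle q_1^*-q_1',u-v'\rangle .
\]
Let $H=C_A\sqrt R$ be a horizon for the blocks adjacent to the junction. Given $\eta\le h^2$, Lemma \ref{lem:shadow}(b) allows us to choose $k_\star$ so that $Q\ge-\eta$ on the left and $Q\le\eta$ on the right, on all blocks that come within time $T$ of the junction.

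Write $q_0=q-tv$ and $q_1'=q'+t'v'$, where $\delta\le t,t'\le H$. Using $q_1^*=q_0^*+\tau_0^*u$, we find
\[
Q^L-Q^R=\langle q_0^*-q,v'-v\rangle+\langle q'-q,u-v'\rangle-t(1-\langle u,v\rangle)-(\tau_0^*+t')(1-\langle u,v'\rangle).
\]
The first term is at most $hY+\Const Hh^2$, where $Y$ is the distance from $q_0^*$ to the line of $x$. The second is at most $\frac{t'}4|u-v'|^2+h^2$. By Lemma \ref{lem:shadow}(a) and \eqref{eq:jump}, $Y^2\le\Const H(Q^L+\eta)$. Since $Q^L\ge-\eta$ and $Q^R\le\eta$, we conclude that
\begin{equation}\label{eq:junction}
|Q^L|+|Q^R|+\delta|u-v|^2+\delta|u-v'|^2\le\Const Hh^2 .
\end{equation}
By Lemma \ref{lem:shadow}(b), a block at time distance $s$ from the junction has energy at most
\[
\Const Hh^2\exp\big(-s/(C_A\sqrt{R+s})\big)+\eta .
\]
For a suitable $\Gamma=C_AR^{\Const}$ and small $\eta$, Lemma \ref{lem:clear} therefore applies to all flights with $|j|\ge2$ within time $T$.

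It also applies to $j=\pm1$, with the same proof. The only new point is the bound \eqref{eq:small} for the velocity $u$. It follows from \eqref{eq:junction} when $h\le h_0$, because $\lambda_0,\lambda_1'\ge\sqrt{\Gamma h}$.

It remains to treat flight $0$. We already know that $\lambda_0^*,\lambda_1^*>0$. Its endpoints are within $e_0/4$ of $q_0$ and within $e_1'/4$ of $q_1'$. These displacements are also $O(h^{3/4})$, so $\tau_0^*\ge\delta$ when $h\le h_0$. By \eqref{eq:junction} and the bound on $Y$, together with its analogue on the right, both endpoints are within $\Const Hh$ of the line of $x$. So the flight lies within $\Const Hh$ of the union of $[q_0,q]$, $[q',q_1']$ and the two small balls just mentioned.

The segment $[q_0,q]$ is at distance at least $\min\{g_0,\delta\}$ from every obstacle except $B_{c_0}$. For $B_{c_1}$ this holds because the distance to it is convex along the flight and vanishes at $q_1$. The segment $[q',q_1']$ is treated in the same way. Hence flight $0$ is clear.

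In all cases we have lower bounds on $\lambda_j^*$ and $\tau_{j-1}^*$, and an upper bound on $\tau_j^*$. So \eqref{eq:wlow} provides $c_\star$.
\end{proof}

Let $\cV_{R,\delta}$ be the set of points of $B(0,R-1)$ at distance at least $2\delta$ from the obstacles. A \emph{move of size $h$} is a map $\vartheta(q,v)=(q+\xi,Ov)$, where $|\xi|\le\delta h$ and $O$ is a rotation with $\|O-1\|\le h$. Moves preserve Lebesgue measure.

\begin{lem}\label{lem:link}
Given $A,R,\delta$, $h\le h_0$ and $\eta>0$, there is $\kappa>0$ with the following property. Let $\omega$ be typical and $A$-tame, and let $F$ be $\{0,1\}$-valued with flux less than $\kappa$ in $B(0,1/\kappa)$. Then, for every move $\vartheta$ of size $h$,
\[
\int_{\cV_{R,\delta}\times\bS}\big[f\,(1-f\circ\vartheta)+(1-f)\,f\circ\vartheta\big]dm\le C_AR^{\Const}h+\eta .
\]
\end{lem}
\begin{proof}
Give $x$ and $x'=\vartheta x$ independent marks. The integral is the measure of the event that $F$ differs on their states at time $0$. By \eqref{eq:robust} and Lemma \ref{lem:moderate}, we may assume that both points are $h$-robust and $T_0$-moderate, at a cost of $C_AR^{\Const}h+\eta/2$.

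Choose $T\ge T_0$ so large that any flight at time distance $t>T$ has its window at time distance between $t/2$ and $2t$, and away from flight $0$. Call the other flights \emph{near}. Take $k_\star$ and $c_\star$ from Lemma \ref{lem:glue}, and then $T'\gg k_\star+T$.

Let $\gamma_{xx}$ be the path of $x$ from its last collision before time $-T'$ to its first one after $T'$. Define $\gamma_{x'x'}$ likewise. By moderation and {\bf (Sep)}, the number of possible such paths is bounded in terms of the parameters. The marked points with a given path $\gamma$ have $\tilde m$-measure at most $2T'\tilde\mu(\gamma)$. So, at a further cost of $\eta/2$, we may assume that $\tilde\mu(\gamma_{xx}),\tilde\mu(\gamma_{x'x'})\ge\kappa_1$, where $\kappa_1>0$ depends only on the parameters.

Form a path $\gamma_{xx'}$ on the glued word. Keep the marks of the flights that are not near. Give each near flight a mark $k_j\le k_\star$ with $\Delta_j\ge c_\star/k_\star$. Neither the old nor the new windows of the near flights reach the times $\pm T'$. So $\gamma_{xx'}$ starts at the first state of $\gamma_{xx}$ and ends at the last state of $\gamma_{x'x'}$. Form $\gamma_{x'x}$ symmetrically.

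The retained factors $\Delta_j$ are unchanged, and the discarded ones are at most $1$. The number of near flights is bounded. Hence, by Proposition \ref{prop:product},
\[
\frac{\tilde\mu(\gamma_{xx'})\,\tilde\mu(\gamma_{x'x})}{\tilde\mu(\gamma_{xx})\,\tilde\mu(\gamma_{x'x'})}=\frac{K(\gamma_{xx'})K(\gamma_{x'x})}{K(\gamma_{xx})K(\gamma_{x'x'})}\ge\kappa_2>0 .
\]
Every path has measure at most $\Const$, so $\tilde\mu(\gamma_{xx'})\ge\const\kappa_1^2\kappa_2$. If the flux is small enough, $F$ is constant along each of $\gamma_{xx}$, $\gamma_{xx'}$ and $\gamma_{x'x'}$. So it agrees on the two states at time $0$.
\end{proof}

\subsection{Invariant functions of bounded variation}\label{sec:bv}
Write $D_vf$ for the derivative of $f$ in the velocity.

\begin{lem}\label{lem:bv}
Let $\omega$ be tame and let $f\in BV_{\rm loc}(\cV\times\bS)$ be bounded and invariant under the flow. Suppose that the mass of $|D_vf|$ over $\cV\cap B(0,R)$ grows at most polynomially in $R$. Then $f$ is constant over each void.
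\end{lem}
\begin{proof}
Write $Df=\xi\,|Df|$, with $\xi$ a unit covector. By invariance $\xi_q\perp v$, so $\xi(x)$ determines a nonzero Jacobi field $y_x$. Let $E$ be the set where the right derivative of $|y_x|$ at time $0$ is nonnegative.

First we show that $|Df|$-almost every $x\in E$ has a regular forward orbit. On a smooth hypersurface, $\xi$ is conormal at $|Df|$-almost every point \cite[Theorem 3.77]{AFP}. By Lemma \ref{lem:sing}, almost every $x$ with a singular forward orbit therefore has $y_x(t^*)=0$ for some $t^*>0$. By convexity $|y_x|$ is then strictly decreasing at time $0$, so $x\notin E$.

Let $E_R$ be the set of points of $E$ over $B(0,R)$ with a regular forward orbit. For almost every $t>0$, almost every such point is not at a collision at time $t$. Near it, $\Phi^t$ is a volume preserving diffeomorphism that preserves $f$. Hence
\[
\int_{E_R}|y_x(t)|\,d|Df|=|D_vf|(\Phi^tE_R),
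\]
and this grows at most polynomially in $t$. On the other hand, \eqref{eq:expand} with $H=O(\sqrt t)$ shows that $|y_x(t)|$ grows faster than any power of $t$, for each $x\in E_R$. By Fatou's lemma, $|Df|(E)=0$.

The same argument, applied to $f(q,-v)$, shows that $|Df|$ vanishes on the set where the left derivative of $|y_x|$ at $0$ is nonpositive. By convexity the two sets cover everything, so $Df=0$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Proposition \ref{prop:compact}}}]
The integrand in Lemma \ref{lem:link} dominates $|f-f\circ\vartheta|$. So, on compact subsets of $\cV\times\bS$, the $f_i$ are asymptotically equicontinuous in $L^1$. A subsequence therefore converges in $L^1_{\rm loc}$ to some $f$, which satisfies the bound of Lemma \ref{lem:link} with $\eta=0$.

Taking $\vartheta$ to be the identity and letting $h\to0$ gives $f(1-f)=0$. General moves give $f\in BV_{\rm loc}$. Moves with $\xi=0$ bound the mass of $|D_vf|$ over the interior of $\cV_{R,\delta}$ by $C_AR^{\Const}$, uniformly in $\delta$.

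Let $\Phi_i$ be the flow in $\omega_i$. Over a ball, the integral of $|f_i\circ\Phi_i^t-f_i|$ is at most $|t|$ times the flux of $F_i$ in a larger ball. So it tends to $0$. Moreover $\Phi_i^t\to\Phi^t$ locally uniformly near every point whose orbit in $\omega$ is regular up to time $t$ and is not at a collision at that time. By Lemma \ref{lem:sing}, almost every point is of this kind. Hence $f$ is invariant, and Lemma \ref{lem:bv} applies.
\end{proof}

\section{The infinite void}\label{sec:perc}
In this section $\rho<\rho_c$.

\subsection{Connections in a bounded region}
The next lemma is a form of the theorem of Grimmett and Marstrand \cite{GM}. We have not found it stated for the vacant set, cf. \cite{DS}, so we include a proof. It follows their scheme, with steering simplified by rotation invariance, in the spirit of \cite{DT}. Its use in Section \ref{sec:good}, together with the uniqueness of $\cV_\infty$, is close to \cite[Section 8]{DERST}.

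\begin{lem}\label{lem:gm}
For each $\ve>0$ there is $n$ such that, for every integer $N\ge2$, with probability at least $1-\ve$ a curve in $\cV\cap B(0,4nN)$ joins $B(0,n)$ to $B(nNe_1,n)$.
\end{lem}
\begin{proof}
Fix $\rho<\rho_1<\rho_2<\rho_c$, and let $\omega_1$ be Poisson of intensity $\rho_1$. Tile space by cubic \emph{cells} of diameter $1/2$. Suppose each cell is emptied independently with a small enough probability $\ve_0$. Comparing the tails of the numbers of points in a cell shows that the result still dominates a Poisson process of intensity $\rho$. So it suffices to prove the claim after such a sprinkling.

Consider the rectangle $[-N,2N]\times[-N,N]$ of $\bZ^2\subset\bZ^d$. To each of its oriented edges $(z,z')$ we assign two independent rounds of sprinkling. In each round, every cell within distance $3n$ of $nz$ is emptied with probability $\ve_1=\ve_0/\Const$. For a suitable $\Const$, the total probability per cell is at most $\ve_0$.

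Remove the centres in $B(0,n/5+1)$. This does not affect the claim. At each stage, let $\cC$ be the component of $B(0,n/5)$ in the current vacant set intersected with $B(0,4nN)$. We reveal $\omega_1$ only in the cells within distance $1$ of $\cC$, so elsewhere it is still Poisson. Call $z$ \emph{reached} if $\cC$ meets $B(nz,n/10)$. We test, one at a time, the edges from a reached site $z$ to an unreached site $z'$. It suffices to show that each test succeeds with conditional probability close to $1$. Indeed, the reached sites then dominate the cluster of the origin in a highly supercritical bond percolation \cite[Lemma 1]{GM}. By Peierls' argument, this cluster contains $Ne_1$ with probability close to $1$, uniformly in $N$.

\emph{First round.} Let $k$ be large and $n\gg k$. The set $\cC$ contains at least $\const n/k$ points of $B(nz,n/5)$ at mutual distance $5k$ or more. With probability close to $1$, all cells within distance $k+1$ of one such point $x$ are emptied. Then $\cC\supset B(x,k)$.

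\emph{Second round.} Let $D$ be the closed ball of centre $x$ and radius $|nz'-x|$, and let $S=B(nz',n/20)$. Let $\eta$ be the probability that, at intensity $\rho_2$, no vacant curve in $D$ joins $B(x,k)$ to $S$. The sphere $\partial D$ is covered by $\Const$ rotations of $S$ about $x$. By the Harris inequality, $\eta^{\Const}$ is at most the probability that $B(x,k)$ misses $\cV_\infty$ at intensity $\rho_2$. So $\eta\to0$ as $k\to\infty$, uniformly in $n$.

Let $\cC^+$ be the closed $3$-neighbourhood of $\cC$. If it meets $S$, then $z'$ is already reached. Otherwise, call a cell a \emph{contact} if it contains a point of $\partial\cC^+$ that is joined to $S$ by a curve in $D$, vacant for $\omega_1$ and avoiding the interior of $\cC^+$. The contacts depend only on unrevealed centres. So they have the same law as for a fresh Poisson process of intensity $\rho_1$.

Add to such a process an independent one of intensity $\rho_2-\rho_1$. If the latter has a point in each contact, then $B(x,k)$ is not joined to $S$ in $D$. Hence the probability of having at most $M$ contacts is at most $\eta C^M$, where $C$ depends only on $d$ and $\rho_2-\rho_1$.

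If there are more than $M$ contacts, then $\const M$ of them are at mutual distance $20$ or more. Emptying all cells within distance $6$ of one of them joins $\cC$ to $S$. This fails for all of them with probability at most $(1-\ve_1^{\Const})^{\const M}$. We choose $M$, then $k$, and then $n$ large.
\end{proof}

\subsection{Good sites}\label{sec:good}
Fix a small $\ve=\ve(d)$ and take $n$ from Lemma \ref{lem:gm}. Only finitely many components of $\cV\cap B(0,n)$ exist, and $\cV_\infty$ is unique. So, for $n'$ large, with probability at least $1-\ve$ at most one component of $\cV\cap B(0,n')$ meets $B(0,n)$ and reaches the boundary. Fix $L=nN\ge4n'$.

Call $z\in\bZ^d$ \emph{simple} if exactly one such component exists around $Lz$. In that case choose a point $y_z\in B(Lz,n)$ in it, by a measurable, translation covariant rule that uses only that component. With probability at least $1-\Const\ve$, the site $z$ and its neighbours $z'$ are simple, and $y_z$ is joined to each $y_{z'}$ by a curve in $\cV\cap B(Lz,4L)$. For small $\delta$, the same holds with curves at distance at least $2\delta$ from the obstacles.

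Call $z$ \emph{good} if this last event occurs and $\omega-Lz$ is $A$-tame, and \emph{bad} otherwise. By \eqref{eq:tame}, for $A$ large the event that $z$ is bad is a union of events $\mathsf B_k(z)$, $k\ge0$, such that
\begin{equation}\label{eq:scales}
\bP(\mathsf B_k(z))\le\Const\ve\,2^{-10dk},\qquad\mathsf B_k(z)\text{ depends only on }\omega\cap B(Lz,5\cdot2^kL).
\end{equation}
We use the sup norm on $\bZ^d$, and call sites at distance one $*$-adjacent. Let $D_z=0$ if $z$ is good. Otherwise let $D_z$ be one plus the diameter of its bad $*$-cluster.

\begin{lem}\label{lem:tail}
If $\ve$ is small enough, then $\bP(D_0\ge r)\le\Const\ve\,r^{-9d}$ for $r\ge1$.
\end{lem}
\begin{proof}
We argue as in \cite{Go}. Let $r_i=100^i$. Let $p_i$ be the probability that a $*$-path goes from $\{|z|\le r_i\}$ to $\{|z|=10r_i\}$ through sites at which some $\mathsf B_k$ with $2^k\le r_i$ occurs. Then $p_0\le\Const\ve$.

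A path as in the definition of $p_{i+1}$ crosses the spheres of radii $200r_i$ and $900r_i$. Either some $\mathsf B_k(z)$ with $2^k>r_i$ and $|z|\le10r_{i+1}$ occurs, or we find there two translates of the event of level $i$. By \eqref{eq:scales} these two are independent. So
\[
p_{i+1}\le\Const p_i^2+\Const\ve\,r_i^{-9d}.
\]
For small $\ve$, induction gives $p_i\le\Const\ve\,r_i^{-9d}$. Finally, $D_0>20r_i$ implies either the event of level $i$, or some $\mathsf B_k(z)$ with $2^k>r_i$ and $|z|\le10r_i$.
\end{proof}

Let $\cI$ be the set of good sites that are not separated from infinity by any bad $*$-cluster. By Lemma \ref{lem:tail}, we may assume that $\bP(0\in\cI)\ge3/4$. For good $z$ we write $\med_z$ for $\med_{y_z}$.

From now on, $C$ denotes constants that may depend on $d$, $\rho$ and the parameters just fixed. Corollary \ref{cor:poincare} gives, for adjacent good sites,
\begin{equation}\label{eq:edge}
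|\med_zF-\med_{z'}F|\le C\cE_z^{1/2},\qquad\cE_z:=\cE(F;B(Lz,C)),\qquad\sum_z\cE_z\le C\cE(F).
\end{equation}

\begin{lem}\label{lem:detour}
\emph{(a)} If a nearest neighbour path $\ell$ joins $z,z'\in\cI$, then
\[
|\med_zF-\med_{z'}F|\le C\sum_{y\in\ell}G_y(F),\qquad G_y(F):=\sum_{|y'-y|\le D_y}\cE_{y'}^{1/2}.
\]
\emph{(b)} For each deterministic $\theta\ge0$ in $\ell^2(\bZ^d)$ there is a random variable $W$ with $\bE W^2\le C\|\theta\|_2^2$, such that $\sum_y\theta(y)G_y(F)\le W\cE(F)^{1/2}$ for all $F$.
\end{lem}
\begin{proof}
The sites that are $*$-adjacent to a finite $*$-connected set, and joined to infinity outside it, form a nearest neighbour connected set \cite{Ti}. For a bad $*$-cluster these sites are good. Follow $\ell$. Whenever it is about to enter a bad cluster, go along this boundary to the site that follows its last visit to the cluster. This is possible because $z,z'\in\cI$. We obtain a path of good sites, each within distance $D_y$ of some $y\in\ell$. So (a) follows from \eqref{eq:edge}.

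For (b), use the Cauchy--Schwarz inequality with
\[
W^2=C\sum_{y'}\Big(\sum_y\theta(y)\mathbf 1_{\{|y'-y|\le D_y\}}\Big)^2 .
\]
By Minkowski's inequality, $(\bE W^2)^{1/2}\le C\|\theta\|_2\sum_y\bP(D_0\ge|y|)^{1/2}$. The last sum is finite by Lemma \ref{lem:tail}.
\end{proof}

The same construction applied to a ray shows that $y_z\in\cV_\infty$ for $z\in\cI$.

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Ergodicity}
\begin{proof}[{\bf\emph{Proof of Theorem \ref{thm:erg}}}]
Let $\omega$ be typical. A recurrent class of the chain is closed. The restriction of $\pi$ to it is subinvariant, hence invariant, so no transition enters it either. Thus, on each component of the graph, either all states are transient, or the chain is irreducible and recurrent. In the latter case it is ergodic.

Suppose that a set of orbits of positive measure returns infinitely often to some ball. The first return map preserves a finite measure on it, so by Poincar\'e's theorem some state of these orbits is recurrent. Hence, on a transient component, $|q_n|\to\infty$ almost everywhere.

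By Corollary \ref{cor:conn}, the states of a bounded void lie in one component, which is therefore recurrent. Since the states determine the orbit, the flow in this void is ergodic, and no other void uses that component. It follows that the states of $\cV_\infty$ form a single component $\mathsf S_\infty$. If it is transient, the orbits escape. If it is recurrent, they visit all its states. In both cases they are unbounded.

Finally, consider the Palm law of the marked collisions in $\cV_\infty$. Under it, $(\omega-c_n,s_n-c_n)$ is a stationary Markov chain. An invariant function of such a chain depends only on the current state and is constant along transitions. By the connectedness of $\mathsf S_\infty$, it is a translation invariant function of $\omega$, and hence a constant. So the collision map seen from the particle is ergodic, and so is its suspension flow.
\end{proof}

We record one more consequence of connectedness. For $s\in\mathsf S_\infty$ and $z\in\cI$, there is a finite $M$ such that, for all $F$,
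\begin{equation}\label{eq:attach}
|F(s)-\med_zF|^2\le M\,\cE(F;B(s,M)).
\end{equation}
Here $B(s,M)$ is centred at the location of $s$. Indeed, take a finite set of states of $\nu_{y_z}$-measure greater than $1/2$. The median lies between the extreme values of $F$ on this set, and each of its states is joined to $s$ in the graph.

\subsection{Transience}
\begin{proof}[{\bf\emph{Proof of Theorem \ref{thm:main}(a)}}]
Fix $z\in\cI$ and $s\in\mathsf S_\infty$. Let $\ell$ be a lattice approximation of a ray from $z$ with uniformly distributed direction. It visits $y$ with probability $\theta(y)\le\Const(1+|y-z|)^{1-d}$. Since $d\ge3$, $\theta$ is square summable.

Let $F$ be finitely supported. Then $\med_{z'}F=0$ for distant good sites $z'$. The detour construction of Lemma \ref{lem:detour}(a), applied to $\ell$, gives $|\med_zF|\le C\sum_{y\in\ell}G_y(F)$. Average over $\ell$, and use Lemma \ref{lem:detour}(b) and \eqref{eq:attach}. We get an almost surely finite $C(\omega,s)$ such that
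\begin{equation}\label{eq:cap}
|F(s)|^2\le C(\omega,s)\,\cE(F)\quad\text{for all finitely supported }F .
\end{equation}
We conclude by the usual comparison of a chain with its symmetric part, cf. \cite{GL}. For a finite set of states $\Lambda\ni s$, let $F$ be the probability of hitting $s$ before leaving $\Lambda$. Then $F(s)=1$ and
\[
\cE(F)=2\langle F,(1-P)F\rangle_\pi=2\pi(s)\operatorname{Prob}_s(\text{leave $\Lambda$ before returning to }s).
\]
If $s$ were recurrent, this would tend to $0$ as $\Lambda$ increases, contradicting \eqref{eq:cap}.

So $\mathsf S_\infty$ is transient, and $|q_n|\to\infty$ almost everywhere. By {\bf (Hor)} the whole flights escape too. Stationarity transfers this conclusion from $m$-almost every initial point to $\mathbf P$.
\end{proof}

\subsection{The diffusive lower bound}
\begin{proof}[{\bf\emph{Proof of Theorem \ref{thm:main}(b)}}]
Let $\mathbf P_0$ be the Palm law of the collisions in $\cV_\infty$. Under it $t_n/n$ tends to a positive constant and $\tau_0$ is integrable. The law under $\mathbf P$ of the last collision before time $0$ is absolutely continuous with respect to $\mathbf P_0$. So it suffices to prove that
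\begin{equation}\label{eq:goal}
\lim_{\ve\to0}\limsup_{N\to\infty}\frac1N\sum_{n<N}\mathbf P_0\big(|q_n-q_0|\le\ve\sqrt N\big)=0 .
\end{equation}
Put $r=\ve\sqrt N$. Let $g$ be the indicator of the states located in $B(0,3r)$, and let
\[
F=\frac1N\sum_{n\ge0}\Big(1-\frac1N\Big)^nP^ng .
\]
Then $0\le F\le1$ and $\pi(F)=\pi(g)$, while $\bE\,\pi(g)\le Cr^d$. Pairing the identity $F-(1-\frac1N)PF=g/N$ with $F$ gives
\begin{equation}\label{eq:res}
\bE\,\cE(F)\le Cr^d/N=C\ve^2r^{d-2}.
\end{equation}
For large $N$, the average in \eqref{eq:goal} is at most $Cr^{-d}\,\bE\,\Sigma$. Here $\Sigma$ is the sum of $\pi(s)F(s)$ over the $s\in\mathsf S_\infty$ located in $B(0,r)$.

We first bound the medians. For good $z$, the measure $\nu_{y_z}$ is at most $C\pi$ and is carried by states located within distance $C$ of $Lz$. Hence
\[
\sum_{z\text{ good}}\med_zF\le C\pi(g).
\]
Fix $K\ge1$. By the ergodic theorem, all but $o(r^d)$ of the sites $z\in\cI$ with $|z|\le r$, in expectation, have the following property: at least half of the sites $z+ne_1$, $1\le n\le Kr$, belong to $\cI$. For such $z$, Lemma \ref{lem:detour}(a) gives
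\[
\med_zF\le\frac C{Kr}\sum_{\substack{1\le n\le Kr\\ z+ne_1\in\cI}}\med_{z+ne_1}F+C\sum_{0\le n\le Kr}G_{z+ne_1}(F).
\]
Sum over $z$. Each site occurs at most $Cr$ times in each of the two sums, and at most $CKr^d$ sites occur. So we may apply Lemma \ref{lem:detour}(b) with $\|\theta\|_2\le C\sqrt K\,r^{1+d/2}$. Together with \eqref{eq:res}, this yields
\begin{equation}\label{eq:medians}
\bE\sum_{z\in\cI,\ |z|\le r}\med_zF\le C\big(K^{-1}+\sqrt K\,\ve+o(1)\big)r^d .
\end{equation}

Now we pass from medians to states. Call $s\in\mathsf S_\infty$ \emph{$M$-attached} if two conditions hold. First, \eqref{eq:attach} holds for some $z\in\cI$ with $Lz\in B(s,M)$. Second, the states located in $B(s,2M)$ have mass at most $M^{d+1}$. Almost surely, each $s$ is $M$-attached for all large $M$. By stationarity, the states located in $B(0,r)$ that are not $M$-attached have expected mass at most $\eta_Mr^d$, where $\eta_M\to0$.

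For the other states we use \eqref{eq:attach} and the Cauchy--Schwarz inequality. For large $r$ we obtain
\[
\bE\,\Sigma\le\eta_Mr^d+C_M\,\bE\sum_{z\in\cI,\ |z|\le r}\med_zF+C_M\,r^{d/2}\big(\bE\,\cE(F)\big)^{1/2}.
\]
The last term is $o(r^d)$ by \eqref{eq:res}. Insert \eqref{eq:medians}, and let $N\to\infty$, $\ve\to0$, $K\to\infty$ and $M\to\infty$, in this order. This proves \eqref{eq:goal}.
\end{proof}

\end{document}
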